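# Pathwise stability of the SLE trace

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Doss-Sussmann (DS) approach is applied to the Loewner equation driven by $\sqrt\kappa B+h$, where $h$ may be chosen with full knowledge of the Brownian path $B$. For $\kappa<4$ we find the exact radius $\rho(\kappa)$ such that, almost surely, every $h$ with $1/2$-Hölder seminorm below $\rho(\kappa)$ gives a simple curve. The curve depends Hölder continuously on $h$. The radius is determined by an eigenvalue problem. It tends to Lind's constant $4$ as $\kappa\downarrow0$ and to zero as $\kappa\uparrow4$. In particular, for $\kappa<4$ the trace survives all Cameron-Martin shifts simultaneously. For every $\kappa>4$ we show that shifts of arbitrarily small energy destroy the trace.

## 1 Introduction

The Loewner chain with a continuous driving function $U$ is determined by the equation
$$\partial_tg_t(z)=\frac{2}{g_t(z)-U(t)},\qquad g_0(z)=z\in\mathbb H,\quad 0\le t\le1. \tag{1}$$
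One says that $U$ *generates a curve* (the trace) if there is a continuous $\gamma:[0,1]\to\overline{\mathbb H}$ with $\gamma(0)=U(0)$ such that, for each $t$, the domain of $g_t$ is the unbounded component of $\mathbb H\setminus\gamma[0,t]$. The curve is *simple* if it is injective and $\gamma(0,1]\subset\mathbb H$.

Two sufficient conditions are classical. The first is deterministic. Put
$$\|h\|:=\sup_{s\ne t}|h(t)-h(s)|/\sqrt{|t-s|}.$$
By Marshall and Rohde [14] and Lind [12], $U$ generates a simple curve if $\|U\|<4$. The constant is sharp [9], and in this class the curve depends continuously on $U$ [13]. The second condition is probabilistic. For a standard Brownian motion $B$, the function $\sqrt\kappa B$ almost surely generates a curve, $\mathrm{SLE}_\kappa$, which is simple exactly when $\kappa\le4$ ([17], and [11] for $\kappa=8$). Neither theorem contains the other.

For Itô equations, the DS approach [5, 21] and rough path theory provide a set of Brownian paths of full measure on which the equation is solved deterministically. This set is invariant under all Cameron-Martin shifts, and the solution depends continuously on the shift. A pathwise understanding of the SLE trace has been sought in [7], [20] and [1]. Friz and Shekhar [7] allow a nonconstant $\kappa<2$ and a drift of finite energy, and Yuan [23] treats nonconstant $\kappa$ in a wider range. In these existence results, as in any application of Girsanov's theorem, the exceptional null set depends on the perturbation. The only simultaneous results known to us concern the one-parameter family $\sqrt\kappa B$: see [22], then [8] for $\kappa<8/3$, and [2] for the weldings.

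In this paper we consider all driving functions
$$U=\sqrt\kappa B+h,\qquad h(0)=0,$$
at once, and we determine when the trace is stable. Let $\mu(a,\sigma)$ be the lowest Dirichlet eigenvalue of
$$-\frac12\frac{d^2}{dx^2}-\Big(\frac{\sigma-x}2-\frac ax\Big)\frac d{dx},\qquad x>0.$$
For $\kappa<4$ define $\rho(\kappa)$ by $\mu\big(2/\kappa,\rho(\kappa)/\sqrt\kappa\big)=1$. Then
$$\rho(\kappa)\ge2\big(\sqrt{4+\kappa}-\sqrt{2\kappa}\big),\qquad\rho(0+)=4,\qquad\rho(4-)=0. \tag{2}$$
The following statements hold almost surely.

- For $\kappa<4$, every $h$ with $\|h\|<\rho(\kappa)$ gives a simple curve, which depends Hölder continuously on $h$ (Theorem 7). Every $h$ of finite energy $\int_0^1h'^2dt$ also gives a simple curve (Corollary 8).
- The radius $\rho(\kappa)$ cannot be enlarged (Theorem 10).
- For $\kappa>4$, there are $h$ of arbitrarily small energy that give no curve at all (Theorem 15).

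Thus the thresholds of Lind and of Rohde and Schramm are the two ends of one critical line. A shift-invariant pathwise theory of the trace exists for $\kappa<4$ and cannot exist for $\kappa>4$. To our knowledge the first statement is new even for a single deterministic $h$ of infinite energy, such as a small multiple of a Weierstrass function of Hölder order $1/2$.

We do not decide the borderline cases $\|h\|=\rho(\kappa)$, and $\kappa=4$ with finite energy. For $\kappa\le4$, sharpness refers to simple curves: we do not claim that the trace disappears above the radius.

The method shares its DS viewpoint with the uniform simulation of the Cox-Ingersoll-Ross process by Milstein and Schoenmakers [15]. After the DS transformation the noise enters an ordinary differential equation only through its values. Between successive passage times an unknown part of the noise may therefore be replaced by an envelope, and the comparison theorem controls all its realizations together. Here the unknown part is $h$, the envelope is a square root, and the passage times are the returns of the Loewner flow to a cone. The use of lifetimes of real solutions goes back to [12], see also [2]. The eigenvalue criterion is modelled on that for Brownian slow points [4].

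Sections 2 and 3 contain the DS form of (1) and auxiliary propositions on $\mu$. Section 4 gives the one-step estimate and Section 5 the stability theorem. Section 6 proves sharpness, and Section 7 treats $\kappa>4$. Constants $c,C$ may change from line to line.

## 2 The Doss-Sussmann transformation

**2.1** Put $a=2/\kappa$ and $W=-B$. In the proofs we write $h$ for the rescaled function $-h/\sqrt\kappa$, and $V=W+h$. Then $Z_t(z)=\kappa^{-1/2}\big(g_t(\sqrt\kappa z)-U(t)\big)$ solves
$$Z_t=z+V_t-V_s+\int_s^t\frac a{Z_r}\,dr \tag{3}$$
with $s=0$. For general $s$, (3) describes the chain restarted at time $s$. The DS variable $A=Z-V$ satisfies $A'=a/(A+V)$. Hence (3) is uniquely solvable for every continuous $V$ until $Z$ reaches zero, and the solution depends continuously on the data. Positive real solutions $X$ are ordered by their initial values $x$, and
$$J_t:=\frac{\partial X_t}{\partial x}=\exp\Big(-a\int_s^tX_r^{-2}dr\Big)\le1. \tag{4}$$
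This is the contraction property of [15, Lemma 2].

Let $H_{s,t}$ be the set of $z\in\mathbb H$ whose solution lives beyond $t$, and let $K_{s,t}=\mathbb H\setminus H_{s,t}$. Let $F_{s,t}:\mathbb H\to H_{s,t}$ be the inverse of $z\mapsto Z_t$, so that $F_{s,t}=F_{s,r}\circ F_{r,t}$. We use three standard facts.

(a) If $\gamma_s(t)=\lim_{y\downarrow0}F_{s,t}(iy)$ exists and is continuous in $t$, then $\gamma_s$ generates the chain restarted at $s$ [17, Theorem 4.1].

(b) If that chain is generated by a curve, then $F_{s,t}$ extends continuously to $\overline{\mathbb H}$ [16, Theorem 2.1].

(c) For $t>s$ the closure of $K_{s,t}$ contains $0$. It contains a real $x\neq0$ if and only if the solution from $x$ reaches zero by time $t$ [3].

**2.2** The value $F_{s,t}(iy)$ is found by solving (3) backwards from time $t$. The time reversal $t\mapsto1-t$ preserves both the law of the increments of $W$ and the seminorm of $h$. In reversed time the equation reads
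$$dZ=dV-\frac aZ\,dt,\qquad Z=X+iY. \tag{5}$$
Here $(\log Y)'=a/|Z|^2$, and the drift of $X$ points towards zero. Therefore
$$0\le(Y^2)'\le2a,\qquad|X_{t'}|\le|X_t|+\operatorname{osc}_{[t,t']}V\quad(t<t'). \tag{6}$$
If the solution starts from $z=iy$ at time $v$, differentiation with respect to $z$ gives
$$y\,\Big|\frac{\partial Z_T}{\partial z}\Big|=Y_T\exp\Big(-2a\int_v^T\frac{Y^2}{|Z|^4}\,dt\Big). \tag{7}$$
For two drivers $V,\tilde V$, apply Gronwall's lemma to the difference of the DS variables, using $a/|Z\tilde Z|\le\frac12(\log Y\tilde Y)'$. We obtain, as in [22],
$$|F_{s,t}(iy)-\tilde F_{s,t}(iy)|\le2\sqrt{1+2a}\;y^{-1}\sup|V-\tilde V|,\qquad0<y\le1. \tag{8}$$

**2.3** Let $x>0$ and let $w$ be continuous with $w_0=0$. Denote by $\zeta_{a,\sigma}(x,w)$ the time at which the solution of
$$R_s=x+w_s+\sigma\sqrt s-\int_0^s\frac a{R_r}\,dr \tag{9}$$
reaches zero. The next lemma eliminates $h$.

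**Lemma 1.** *Let $\|h\|\le\sigma$. Suppose that $X_s=X_0+w_s+h_s-h_0-A_s$ is positive on $[0,L)$, where $X_0\le x$, $A_0=0$ and $A'\ge a/X$. Then $\zeta_{a,\sigma}(x,w)\ge L$.*

**Proof.** Put $f_s=x+w_s+\sigma\sqrt s$. Since $0<X\le f-A$, we have $A'\ge a/(f-A)$. The function $f-R$ solves the corresponding equation with the same initial value. By the comparison theorem $A\ge f-R$, so $R\ge X$ as long as both are defined. Thus $R$ does not reach zero before $L$. ∎

## 3 Auxiliary propositions

**3.1** Let $w$ in (9) be a Brownian motion. In the time $\tau=\log s$, the process $\xi=R_s/\sqrt s$ is a diffusion killed at zero, with generator
$$\mathcal L=\frac12\frac{d^2}{dx^2}+b(x)\frac d{dx},\qquad b(x)=\frac{\sigma-x}2-\frac ax.$$
Its semigroup $P_\tau$ is symmetric with respect to $m(dx)=x^{-2a}e^{\sigma x-x^2/2}dx$. The precise definition of $\mu$ is
$$\mu(a,\sigma)=\inf_{\varphi\in C_c^\infty(0,\infty)}\frac{\int\varphi'^2\,dm}{2\int\varphi^2\,dm}. \tag{10}$$
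Multiplication by the square root of the density of $m$ turns $-\mathcal L$ into the Schrödinger operator with potential
$$\frac{b^2+b'}2=\frac{a(a+1)}{2x^2}-\frac{a\sigma}{2x}+\frac{(x-\sigma)^2}8+\frac a2-\frac14. \tag{11}$$
The spectrum is discrete, and $\mu$ is a simple eigenvalue with a positive eigenfunction. By Hardy's inequality the form domain does not depend on $a>0$ or $\sigma$. Hence $\mu$ is real analytic in each of these parameters [10, Ch. VII, §4].

**Proposition 2.** *Let $p(x,\tau)$ be the probability that $\xi$, started from $x$, lives beyond $\tau$. With $\mu=\mu(a,\sigma)$ we have*
$$p(1,\tau)\le Ce^{-\mu\tau},\qquad P_\tau\mathbf 1_{[1,\infty)}(1)\ge ce^{-\mu\tau}\ \text{ for large }\tau, \tag{12}$$
$$P\big(\zeta_{a,\sigma}(x,W)\ge L\big)\le C(x^2/L)^\mu,\qquad x,L>0. \tag{13}$$

**Proof.** Near zero $b(x)\le-a/(2x)$. Comparison with the Bessel process of dimension $1-a$ gives $p(x,1)\le Cx^{1+a}$, so $p(\cdot,1)\in L^2(m)$. Consequently $\|p(\cdot,\tau)\|_{L^2(m)}\le Ce^{-\mu\tau}$ for $\tau\ge1$. The function $p$ increases in $x$, and $m[x,x+1]\ge ce^{-2x^2/3}$ for $x\ge1$. Hence
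$$p(x,\tau)\le Ce^{x^2/3}e^{-\mu\tau},\qquad x\ge1,\ \tau\ge0,$$
which contains the first bound in (12).

At time $s=x^2$, equation (9) gives $\xi\le1+\sigma+G$ with $G$ standard normal. Since $E\exp\big((1+\sigma+G^+)^2/3\big)<\infty$, the Markov property yields (13).

Finally, $e^{\mu\tau}P_\tau\mathbf 1_{[1,2]}$ converges in $L^2(m)$ to a positive function. So for large $\tau$ it is at least $c$ at some point of $[1/2,1]$. Since $P_\tau\mathbf 1_{[1,\infty)}$ is increasing, the second bound in (12) follows. ∎

**3.2** We now locate the critical value of $\sigma$.

**Proposition 3.** *The function $\sigma\mapsto\mu(a,\sigma)$ decreases strictly from $a+1/2$ to $0$. For $a>1/2$ let $\sigma_*(a)$ be the root of $\mu=1$, and for $a\le1/2$ put $\sigma_*(a)=0$. Then $\rho(\kappa)=\sqrt\kappa\,\sigma_*(2/\kappa)$ satisfies (2).*

**Proof.** For $\sigma=0$ the positive eigenfunction is $x^{1+2a}$, with eigenvalue $a+1/2$. By (12) and comparison of drifts, $\mu$ is nonincreasing in $\sigma$. Take in (10) a fixed test function that vanishes on $(0,1]$ and equals $1$ on $[2,\infty)$. The quotient is $O(e^{-\sigma})$, so $\mu\to0$. An analytic, monotone and nonconstant function is strictly monotone.

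For any positive $\varphi$ we have $\mu\ge\inf(-\mathcal L\varphi/\varphi)$. With $\varphi=x^k$ and $0<k<1+2a$ this gives
$$\mu\ge\frac k2\Big(1-\frac{\sigma^2}{4(1+2a-k)}\Big).$$
For $a>1/2$ and $k=\sqrt{2(1+2a)}$, the right side exceeds $1$ when $\sigma<2(\sqrt{1+2a}-\sqrt2)$. This is the inequality in (2).

For $\sigma=\sqrt{8a}$ we have $b=-(x-x_0)^2/(2x)$ with $x_0=\sqrt{2a}$. On $[x_0,x_0+3]$ the potential (11) is at most $81/(16a)$. So $\mu\le\pi^2/18+81/(16a)<1$ for $a\ge12$. Thus $\rho(\kappa)<4$ for small $\kappa$, and $\rho(0+)=4$.

The limit $\rho(4-)=0$ follows from continuity in $a$, because $\mu(1/2,\sigma)<1$ for $\sigma>0$. ∎

## 4 One-step estimate

In this section we work in reversed time, and $W$ is continued to a Brownian motion on $[0,\infty)$. Fix $a>1/2$ and $0\le\sigma<\sigma_*(a)$. Choose $a'<a$ with $\mu:=\mu(a',\sigma)>1$, and put $\zeta=\zeta_{a',\sigma}$. Fix constants
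$$2<\nu<\lambda<2\mu,\qquad\frac a{1+K^{-2}}=a',\qquad\eta=\frac1{60a},\qquad C_0=2K+3+\sigma\sqrt{2/a}.$$

**4.1** A *node* is a pair $(p,r)$, where $r$ is an integer power of $2$ and $p\ge0$ is a multiple of $\eta r^2$. A *step* is a pair of nodes $(p,r)\to(p',r')$ with
$$r'\ge r,\qquad L:=p'-p\ge r'^2/(7a).$$
For a step put
$$q=p+2r^2/a,\qquad\omega=r^{-1}\operatorname{osc}_{[p,\min(q,p')]}W.$$
Call the step *open* if $p'\le q$, or if for one of the two signs
$$\zeta\Big(C_0r(1+\omega),\ \pm(W_{q+\cdot}-W_q)\Big)\ge p'-q.$$
For a parameter $\Lambda>0$ its *weight* is
$$\exp\big(-\Lambda(1+\omega)^{-4}\big)\,\mathbf 1\{\text{the step is open}\}.$$
The weight depends only on the increments of $W$ in $[p,p']$. It does not depend on $h$.

Let $Z$ solve (5). A time is a *visit* if $|X|\le KY$ at that time. The node of a time $v$ is $(p,r)$, where $r\le Y_v<2r$ and $p\le v<p+\eta r^2$.

**Lemma 4.** *Let $\|h\|\le\sigma$ and let $v$ be a visit with node $(p,r)$. Let $v'\ge v+r^2/a$, and suppose that there is no visit in $(v+r^2/a,v')$. Then the nodes of $v$ and $v'$ form an open step, and*
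$$\int_v^{v'}\frac{Y^2}{|Z|^4}\,dt\ge c_0(1+\omega)^{-4}, \tag{14}$$
*where $c_0>0$ depends only on the constants fixed above.*

**Proof.** By (6), $r'\ge r$ and $r'^2\le4r^2+2a(v'-v)\le6a(v'-v)$. Hence
$$p'-p\ge v'-v-\eta r'^2\ge r'^2/(7a),$$
so the nodes form a step. Again by (6), on $[v,\min(q,p')]$ we have
$$|X|\le C_0r(1+\omega),\qquad r\le Y\le3r.$$
This interval contains $[v,v+\eta r^2]$, which gives (14).

If $p'>q$, there is no visit in $[q,p')$. On this interval $X$ has constant sign and $a|X|/|Z|^2\ge a'/|X|$. Lemma 1, applied to $|X|$ with parameter $a'$, shows that the step is open. ∎

**4.2** The condition $\mu>1$ makes it possible to sum over all positions of the next node.

**Lemma 5.** *If $\Lambda$ is large enough, then for every node $(p,r)$*
$$\sum_{(p',r')}(r'/r)^\lambda\,E\big[\text{weight of }(p,r)\to(p',r')\big]\le\tfrac12.$$

**Proof.** Let $\omega^*=r^{-1}\operatorname{osc}_{[p,q]}W\ge\omega$. Its law does not depend on the node. If $L\ge4r^2/a$, then $p'-q\ge L/2$. By (13), conditionally on $W$ up to time $q$, the step is then open with probability at most $C(1+\omega^*)^{2\mu}(r^2/L)^\mu$. For smaller $L$ this bound is trivial. So the expected weight is at most $\varepsilon(\Lambda)(r^2/L)^\mu$, where
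$$\varepsilon(\Lambda)=C\,E\big[(1+\omega^*)^{2\mu}e^{-\Lambda(1+\omega^*)^{-4}}\big]\to0\quad\text{as }\Lambda\to\infty.$$
For fixed $r'$, the lengths $L$ are spaced by $\eta r'^2$ and are at least $r'^2/(7a)$. As $\mu>1$, we get $\sum_{p'}L^{-\mu}\le Cr'^{-2\mu}$. The whole sum is thus at most $C\varepsilon(\Lambda)\sum_{r'\ge r}(r/r')^{2\mu-\lambda}\le C\varepsilon(\Lambda)$. ∎

## 5 Stability theorem

Fix $\Lambda$ as in Lemma 5. A *chain* is a sequence of $n\ge0$ consecutive steps $(p_0,r_0)\to\dots\to(p_n,r_n)$ with $p_0\le1$ and $r_0\le1$. Define
$$N(W)=\sum_{\text{chains}}r_0^{\nu}\,(r_n/r_0)^\lambda\prod_{\text{steps}}\text{weight}.$$
The weights along a chain are independent, and there are $O(r_0^{-2})$ choices of $p_0$. So Lemma 5 gives
$$EN(W)\le C\sum_{r_0\le1}r_0^{\nu-2}\sum_{n\ge0}2^{-n}<\infty. \tag{15}$$
The rest of the argument is deterministic.

**Proposition 6.** *There are $\alpha,M,C>0$ with the following property. If $N(W)<\infty$ and $\|h\|\le\sigma$, then*
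$$y|F_{s,t}'(iy)|\le CN(W)^{1/M}y^\alpha,\qquad0\le s\le t\le1,\ 0<y\le1, \tag{16}$$
*and no real solution of (3), started at any time from any $x\ne0$, reaches zero.*

**Proof.** Consider (5) on $[v_0,T]\subset[0,1]$ with $Z_{v_0}=iy$. Suppose that $v_k$ is given, with node $(p_k,r_k)$. If $v_k+r_k^2/a>T$, stop and put $n=k$. Otherwise let $v_{k+1}$ be the first visit in $[v_k+r_k^2/a,T]$, or $T$ if there is none.

The procedure terminates, and each $v_k$ with $k<n$ is a visit. By Lemma 4 the nodes form a chain of open steps. Let $\omega_k$ be the oscillation parameter of the $k$-th step and $G=\sum_{k<n}(1+\omega_k)^{-4}$. The definition of $N$ gives
$$r_n^\lambda e^{-\Lambda G}\le N(W)\,y^{\lambda-\nu}.$$
By (6), $Y_T\le3r_n$ and $r_n\le\sqrt{1+2a}$. By (7) and (14), the left side of (16) is at most $3r_ne^{-2ac_0G}$. Raise this to the power $M=\max(\lambda,\Lambda/(2ac_0))$. We obtain (16) with $\alpha=(\lambda-\nu)/M$.

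Now suppose that a real solution of (3) reaches zero. In reversed time we get a real solution of (5) of constant sign on some interval $(v,v+d]$, with $X_{v+}=0$. Fix a node $(p',r')$ with $p'\in(v+d/2,v+d]$ and $r'^2/(7a)\le d/2$. For small $r$ let $(p,r)$ be the node with $p\le v<p+\eta r^2$. Then $|X_q|\le C_0r(1+\omega)$, so the step $(p,r)\to(p',r')$ is open by Lemma 1. Therefore
$$N(W)\ge e^{-\Lambda}r^\nu(r'/r)^\lambda.$$
The right side tends to infinity as $r\downarrow0$, a contradiction. ∎

We state the theorem in the original scaling.

**Theorem 7.** *Let $0<\kappa<4$ and $0\le\rho_0<\rho(\kappa)$. There are $\alpha'>0$ and an almost surely finite random variable $C_B$ such that the following holds almost surely. For every $h$ with $h(0)=0$ and $\|h\|\le\rho_0$, the function $\sqrt\kappa B+h$ generates a simple curve $\gamma^h$. For any two such functions,*
$$\sup_{0\le t\le1}|\gamma^h(t)-\gamma^{\tilde h}(t)|\le C_B\sup_{0\le t\le1}|h(t)-\tilde h(t)|^{\alpha'}. \tag{17}$$

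**Proof.** Take $\sigma=\rho_0/\sqrt\kappa$. By (15), $N(W)<\infty$ almost surely. By (16), $F_{s,t}(iy)$ converges as $y\downarrow0$ to a limit $\gamma_s(t)$, with error $O(y^\alpha)$ uniformly in $s,t,h$. The limit is continuous in $t$, and by (a) it generates the chain restarted at $s$. Together with (8), this bounds the left side of (17) by
$$C_B\big(y^\alpha+y^{-1}\sup|h-\tilde h|\big),\qquad 0<y\le1.$$
Optimizing in $y$ gives (17) with $\alpha'=\alpha/(1+\alpha)$.

It remains to prove simplicity. The point $\gamma_s(t)$ is not a real $x\ne0$. Indeed, the solution from $x$ lives beyond $t$, whereas the flow maps $F_{s,t}(iy)$ to $iy\to0$.

Suppose that $\gamma_s(t)=0$ for some $s<t$. For $s<r<t$, fact (b) gives $\gamma_s(t)=F_{s,r}(\gamma_r(t))$. Hence $\gamma_r(t)\notin\mathbb H$, so $\gamma_r(t)=0$ and $\gamma_s(r)=F_{s,r}(0)=0$. Then $\gamma_s$ vanishes on $[s,t]$, which is impossible since $K_{s,t}\ne\emptyset$.

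Thus $\gamma_s(t)\in\mathbb H$ for all $s<t$. It follows that $\gamma_0(t)=F_{0,s}(\gamma_s(t))$ lies in $H_{0,s}$, which is disjoint from $\gamma_0[0,s]\cup\mathbb R$. ∎

**Corollary 8.** *Let $0<\kappa<4$. Almost surely, $\sqrt\kappa B+h$ generates a simple curve for every $h$ such that*
$$\lim_{\delta\downarrow0}\ \sup_{0<|t-s|\le\delta}\frac{|h(t)-h(s)|}{\sqrt{|t-s|}}<\rho(\kappa).$$
*This includes all $h$ of finite energy and all $h$ that are Hölder continuous of an order greater than $1/2$.*

**Proof.** Use a sequence $\rho_0\uparrow\rho(\kappa)$. Divide $[0,1]$ into finitely many intervals on each of which the seminorm of $h$ is at most one such $\rho_0$. Continue $h$ by constants outside a given interval. The proof of Theorem 7 shows that the chain restarted at the left endpoint is generated by a simple curve on that interval. By (b), these curves concatenate to a simple curve. ∎

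**Remark 9.** The condition $N<\infty$ is a deterministic criterion involving only oscillations and lifetimes of real solutions. It also gives the simple curves of Lind's theorem. Take $a=2$, $W\equiv0$, $\sigma<4$, and $a'<2$ with $\sigma^2<8a'$. Then $b\le\sigma/2-\sqrt{2a'}<0$, so $\zeta(x,0)\le Cx^2$, and Lemma 5 holds with any $\mu>1$.

## 6 Trajectories that reach zero

Above the critical value, the envelope used in Lemma 1 is itself a perturbation that forces a collision, provided it is placed at a suitable exceptional time.

**Theorem 10.** *Let $\kappa>0$ and $\rho_0>\rho(\kappa)$. Almost surely there is an $h$ with $h(0)=0$ and $\|h\|\le\rho_0$ such that $\sqrt\kappa B+h$ does not generate a simple curve.*

**Proof.** Put $\sigma=\rho_0/\sqrt\kappa$, so that $\mu=\mu(a,\sigma)<1$. We first work on the time interval $[0,2]$. For $t\in[1,2]$ and small $\varepsilon>0$ consider the solution of
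$$R_s=\sqrt\varepsilon+W_{t-s}-W_{t-\varepsilon}+\sigma(\sqrt s-\sqrt\varepsilon)-\int_\varepsilon^s\frac a{R_r}\,dr,\qquad s\ge\varepsilon.$$
Let $E_t$ be the event that it lives up to $s=1$ and that $R_1\ge1$. By (12),
$$c\varepsilon^\mu\le P(E_t)\le C\varepsilon^\mu.$$
The event $E_{t+d}$ requires the solution attached to $t+d$ to live up to $s=d$. This requirement depends only on the increments of $W$ in $[t,t+d]$, so it is independent of $E_t$. Its probability is at most $C(\varepsilon/d)^\mu$. Therefore
$$P(E_t\cap E_{t+d})\le C\varepsilon^{2\mu}d^{-\mu}.$$
Since $\mu<1$, the second moment inequality shows that $\int_1^2\mathbf 1_{E_t}dt>0$ with probability at least $c>0$, uniformly in small $\varepsilon$. With probability at least $c$, then, there are $\varepsilon_n\downarrow0$ and $t_n\to t$ for which the corresponding events occur.

Put $h_n(r)=\sigma\big(\sqrt{(t_n-r)^+}-\sqrt{t_n}\big)$, so that $\|h_n\|=\sigma$. The function $r\mapsto R_{t_n-r}$ solves (3) with $V=W+h_n$. Hence the solution of (3) started from $1$ at time $t_n-1$ comes down to $\sqrt{\varepsilon_n}$ by time $t_n$. The $h_n$ converge uniformly to an $h$ with $\|h\|\le\sigma$. By continuous dependence, the solution for $W+h$ started from $1$ at time $t-1$ reaches zero by time $t$. By (c), the chain is not generated by a simple curve.

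By scaling, such a collision can be produced in each interval $[2^{-j},2^{-j+1}]$ with the same positive probability. These events are independent, so almost surely one of them occurs. ∎

## 7 Loss of the trace for $\kappa>4$

Henceforth $a<1/2$. For a positive solution $X$ of (3), put
$$du=dt/X^2,\qquad Q=\text{const}\cdot J/X,$$
with $J$ from (4) and any positive constant. We call $u$ the *clock* and $\int Q\,du$ the *area*.

**7.1** The following deterministic criterion detects the absence of a trace.

**Lemma 11.** *Let $X$ start at time $0$ and live on $[0,\tau)$, where $\tau\le1$. Suppose that its area is finite and that $Q$ has no limit in $[0,\infty]$ as $t\uparrow\tau$. Then the chain is not generated by a curve.*

**Proof.** Take $Q=J/X$. Let $Z$ start from $X_0+iy$, and put $e=(Z-X)/J$. Then
$$Z=X(1+eQ),\qquad e_0=iy,\qquad\frac{d\log e}{du}=\frac{aeQ}{1+eQ}.$$
As long as $|e-iy|\le y/2$ we have $|1+eQ|\ge1/2$, so the last derivative is at most $3ayQ$ in modulus. For all small $y$ the bound on $e$ therefore persists up to $\tau$, and $e$ converges to a nonreal limit. Consequently $\arg Z_t=\arg(1+eQ)$ has no limit as $t\uparrow\tau$.

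Suppose that $\gamma$ generates the chain, and choose such a $y$ with $z=X_0+iy\ne\gamma(\tau)$. For $s<t<\tau$, the function $f=\arg Z_t-\arg Z_s$ is harmonic in $H_{0,t}$ and bounded by $\pi$. We claim that $f$ tends to zero at every finite boundary point $w\notin\gamma[s,t]$.

Let $w_n\to w$ and, along a subsequence, $Z_s(w_n)\to w'$. By (b), $F_{0,s}(w')=w$. If $w'$ were in the closure of $K_{s,t}$, it would be a limit of points of $\mathbb H\cap\partial K_{s,t}$. The map $F_{0,s}$ sends these points into $H_{0,s}\cap\partial H_{0,t}\subset\gamma[s,t]$, which would give $w\in\gamma[s,t]$. So $w'$ is outside this closure, and it is real because $w\notin H_{0,t}$. By (c), the solution from $w'$ at time $s$ keeps its sign up to time $t$. Hence $f(w_n)\to0$, as claimed.

It follows that $|f(z)|/\pi$ is at most the probability that a planar Brownian motion from $z$ hits $\gamma[s,\tau]$ no later than it leaves $\mathbb H$. This probability tends to zero as $s\uparrow\tau$. Thus $\arg Z_t(z)$ converges, a contradiction. ∎

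**7.2** Call a solution *free* on an interval where $h$ is constant. In its own clock, the logarithm of a free solution is a Brownian motion with drift $a-1/2$ (Lamperti's relation, see [18, Ch. XI]). The solution reaches zero in finite time, and its clock then tends to infinity. Moreover, $\ell=-\log Q$ is a Brownian motion with drift $\beta/2$, where
$$\beta=4a-1\in(-1,1).$$
For a polygonal function $\psi$ on $[0,S]$ with $\psi(0)=\ell_0$, and for $A>0$, we have
$$P\Big(\sup_{[0,S]}|\ell-\psi|\le A\Big)\ge\exp\Big(-\frac12\int_0^S(\psi'-\beta/2)^2du-\frac{\pi^2S}{8A^2}\Big). \tag{18}$$
This follows from the Cameron-Martin formula, Jensen's inequality and the bound $P(\sup_{[0,S]}|W|\le A)\ge e^{-\pi^2S/(8A^2)}$.

For two free solutions $X<X'$ put $v=X/X'$ and $r=-\log v$. In the clock of $X$, with $d\hat W=dW/X$,
$$dr=(\tfrac12-a)(1-v^2)\,du-(1-v)\,d\hat W. \tag{19}$$

A perturbation of small energy can move a solution onto a neighbouring free solution.

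**Lemma 12.** *Let $T$ be a stopping time, $X_T=x$, $0<\varepsilon\le1/32$ and $T_1=T+\varepsilon x^2$. With conditional probability at least $1-16\varepsilon$, there is an interval $I\subset[x/2,2x]$ of length at least $\varepsilon x/2$, known at time $T_1$, with the following property. For each $y\in I$, some perturbation on $[T,T_1]$ of energy at most $C\varepsilon$ brings the solution to $X_{T_1}=y$. Meanwhile the solution stays in $[x/2,2x]$ and below the free one, and $Q_T/4\le Q\le4Q_T$.*

**Proof.** Suppose that $|W-W_T|\le x/4$ on $[T,T_1]$. By Doob's inequality this has the stated probability. The free solutions from $[(1-\varepsilon)x,x]$ then stay in $[x/2,2x]$. By (4), their values at $T_1$ fill an interval $I$ of length at least $\varepsilon x/2$.

Let $X^0$ be the free solution from $x$, and let $X^1$ be the one ending at $y$. Put $X=(1-\phi)X^0+\phi X^1$, where $\phi=(t-T)/(\varepsilon x^2)$. Then $X$ solves (3) with
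$$h'=\frac{X^1-X^0}{\varepsilon x^2}+a\Big(\frac{1-\phi}{X^0}+\frac\phi{X^1}-\frac1X\Big).$$
By (4), $|X^1-X^0|\le\varepsilon x$. So $|h'|\le C/x$, and the energy is at most $C\varepsilon$. The bounds on $Q$ follow from (4). ∎

We call this operation *switching*. The choice of $y$ may depend on the future of $W$. We use it to make a small $Q$ rise briefly to order one, at little cost in area.

**7.3** For $4<\kappa<8$ we have $0<\beta<1$. The martingale $Q^\beta$, and a two-point estimate of the kind proved below, appear in Schramm and Zhou [19].

**Lemma 13.** *Let $4<\kappa<8$ and $0<\varepsilon\le1/32$. There are $q_0,p>0$ such that, if $Q_T\le q_0$, the following has conditional probability at least $p$. Some point dividing $I$ in a rational ratio has the property that, after switching to it, the free continuation reaches $Q=1$ and has area at most $\varepsilon$.*

**Proof.** Consider first one free solution with $Q_0\le\eta:=\varepsilon/8$. Let $S$ be the clock time at which $Q$ reaches $\eta$. Then $P(S<\infty)=(Q_0/\eta)^\beta$. The drift of $Q^{1+\beta}$ is $(1+\beta)Q^{1+\beta}/2$. By the Markov property,
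$$E\Big[\int_0^SQ\,du;\ S<\infty\Big]=E\int_0^SQ\,(Q/\eta)^\beta du\le2\eta\,P(S<\infty).$$
So, given $S<\infty$, the area up to $S$ is at most $\varepsilon/2$ with probability at least $1/2$.

After $S$, let $\ell$ follow within distance $1$ a polygon that goes down to $-1$ and then up to a high level in a short time. By (18) this has positive probability. Since $\beta>0$, the area remaining afterwards is small with probability at least $1/2$. Altogether,
$$P\big(Q\text{ reaches }1,\ \text{area}\le\varepsilon\big)\ge c(\varepsilon)\,Q_0^\beta. \tag{20}$$

Next consider two free solutions $X<X'$ with $Q_0,Q_0'\le1$. We have $dQ^\beta=-\beta Q^\beta d\hat W$ and $dQ'^\beta=-\beta vQ'^\beta d\hat W$. By (19) and Itô's formula, the process
$$\mathcal M=(QQ')^\beta\coth^\beta(r/4)=(QQ')^\beta\Big(\frac{1+\sqrt v}{1-\sqrt v}\Big)^\beta$$
has drift $-\frac34\beta^2\sqrt v\,(1-\sqrt v)^2\mathcal M\le0$. Stop it when $Q$ or $Q'$ first equals $1$. The conditional probability that the other one also reaches $1$ is then $(QQ')^\beta\le\mathcal M$. Hence
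$$P(Q\text{ and }Q'\text{ both reach }1)\le(Q_0Q_0')^\beta(1+4/r_0)^\beta. \tag{21}$$

Now put $q=Q_T\le\eta/4$, and work on the event of Lemma 12. Take $n\ge q^{-\beta}$ equally spaced points of $I$, and count those with the required property. By (20), the mean of this count is at least $cnq^\beta$. By (21), its second moment is at most
$$Cnq^\beta+Cq^{2\beta}\sum_{j\ne k}\big(\varepsilon|j-k|/n\big)^{-\beta}\le C(\varepsilon)\,n^2q^{2\beta}.$$
The second moment inequality completes the proof. ∎

**7.4** For $\kappa\ge8$ we have $-1<\beta\le0$. Now $Q$ rises by itself, and the difficulty is to make it small again.

**Lemma 14.** *Let $\kappa\ge8$. There are $\lambda>1$ and $A,C>0$ such that the following holds if $Q_T=e^{-H}$ with $H$ large. Outside an event of conditional probability $C/H$, there are a stopping time $T'$ and a perturbation on $[T,T']$, known at time $T'$ and of energy at most $C/H$, such that the solution stays below the free one and*
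$$\sup_{[T,T']}Q\ge e^{-A},\qquad\int_T^{T'}Q\,du\le CH^{-1/2},\qquad Q_{T'}\le e^{A-\lambda H}.$$

**Proof.** Since $(1-\beta)^2<4$, we can choose $\lambda>1$, $A>0$ and $\theta>0$ with
$$\lambda(1-\beta)^2/4+\lambda\pi^2/(4A^2)<1-2\theta. \tag{22}$$
Apply Lemma 12 with $\varepsilon=1/H$. Choose points $y_0<\dots<y_n$ of $I$ with spacing $xe^{-(1-\theta)H}$, where $n\ge e^{(1-\theta)H}/(3H)$. Let $X^j$ be the solution that switches to $y_j$ and then continues freely. Let $\tau_j$ be the time at which it reaches zero. These times are nondecreasing in $j$.

Put $L=8\log H$, and let $S_j<\tau_j$ be the first time after $T_1$ at which $\ell^j=L$. Call $j\ge1$ *available* if $S_j>\tau_{j-1}$ and the clock of $X^j$ advances by at most $H^4$ during $[T_1,S_j]$. The drift of $\ell^j$ is nonpositive, so the second condition fails with probability at most $C/H$.

For the first condition put $D=(X^j-X^{j-1})/J^j$, where $J^j$ is computed from time $T_1$. Since $X^j/J^j\ge D$, we have
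$$Q^j\le8e^{-\theta H}D_{T_1}/D\qquad\text{up to time }\tau_{j-1}.$$
With $v=X^{j-1}/X^j$, direct differentiation gives $d\log D=-av(1-v)\,du$ in the clock of $X^{j-1}$. By (19) and $a\le1/4$, the drift of the bounded process $v^{1/4}$ is at most $-v(1-v)/32$. Hence
$$E\int v(1-v)\,du\le32.$$
On the event $S_j\le\tau_{j-1}$, the quantity $\log D$ falls by at least $\theta H/2$. This event therefore has probability at most $C/H$. By Markov's inequality, at least $n/2$ indices are available outside an event of probability $C/H$.

Let $\psi$ be the polygon that goes from $L$ to $0$ in time $H^{-1/2}$, returns to $L$ in the same time, and then rises to $\lambda H$ with slope $1/2$. An available $j$ is *successful* if, after $S_j$, the process $\ell^j$ follows $\psi$ within distance $A$. The first two pieces of $\psi$ contribute $O(H^{1/2}L^2)$ to the exponent in (18). By (22), the conditional probability of success is at least $\pi_H=e^{-(1-2\theta)H}$ for large $H$.

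The availability of $j$ is known at time $\max(S_j,\tau_{j-1})$, and its success is known at time $\tau_j$. Condition successively at the increasing stopping times $\max(S_j,\tau_{j-1})$. The probability of having at least $n/2$ available indices and no success is then at most
$$(1-\pi_H)^{n/2}\le C/H.$$

Let $T'$ be the first time at which a success is completed, and use the corresponding switch. The area up to $S_j$ is $O(H^4e^{-L})$. The first two pieces of $\psi$ contribute area $O(H^{-1/2})$, and the last one contributes $O(e^{-L})$. The other two bounds are immediate from the shape of $\psi$. ∎

**7.5** We now repeat these operations infinitely often.

**Theorem 15.** *Let $\kappa>4$. Almost surely, for every $\delta>0$ there is an $h$ with $h(0)=0$ and $\int_0^1h'^2dt\le\delta$ such that $\sqrt\kappa B+h$ does not generate a curve.*

**Proof.** Almost surely, the free solution from $x=1/j$ reaches zero before time $1$ for all large $j$. All solutions constructed below lie beneath the free one. So it suffices to fix $x$ and $\delta$, and to find almost surely a perturbation of energy at most $\delta$ for which the area is finite and
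$$\liminf Q=0<\limsup Q$$
as the switching times increase to their limit. We keep $h$ constant after that limit, and Lemma 11 then applies.

*The case $\kappa\ge8$.* Choose the constant in $Q$ so that $Q_0=e^{-H_0}$, and apply Lemma 14 repeatedly. For large $H_0$, the successive depths $H_k$ grow at least geometrically. The total probability of failure and the total energy are at most $C/H_0$. The total area is finite, $Q\ge e^{-A}$ occurs at every stage, and $Q$ tends to zero along the ends of the stages. Now let $H_0\to\infty$.

*The case $4<\kappa<8$.* Consider a solution that is free after some stopping time and reaches zero at time $\tau$. As $\beta>0$, its area is finite and $Q\to0$. Let $T_i\uparrow\tau$ be the times at which its clock has advanced by $i$ since it became free.

Fix $\varepsilon$, and let $E_i$ be the event of Lemma 13 for $T=T_i$. Switched solutions lie beneath the given one, so every $E_i$ is determined by time $\tau$. Almost surely $P(E_i\mid\mathcal F_{T_i})\ge p$ for all large $i$. Brownian martingales are continuous, so for each $k$
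$$\mathbf 1\Big\{\bigcup_{i\ge k}E_i\Big\}=\lim_{l\to\infty}P\Big(\bigcup_{i\ge k}E_i\,\Big|\,\mathcal F_{T_l}\Big)\ge p.$$
Thus infinitely many $E_i$ occur almost surely.

Starting from the free solution, consider all solutions obtained by finitely many switches, each specified by an index $i$, a rational $\varepsilon$ and a rational ratio in $I$. They form a countable family, and each of them is free after a stopping time. Hence the preceding conclusion holds for all of them and all rational $\varepsilon$ simultaneously.

We may now choose switches one after another, with rational $\varepsilon_k$ of sufficiently small sum. The $k$-th switch is made after the previous rise of $Q$ to $1$, at a time when $Q\le\varepsilon_k$. It costs at most $C\varepsilon_k$ in energy and in area, and it produces a new rise to $1$. The limiting solution has the required properties. ∎
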